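\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\E}{\mathbb{E}}

\title{Dynamic Spanning Trees of Polylogarithmic Stretch\\ in Subpolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a fully dynamic algorithm that maintains a spanning forest of average stretch $O(\log^8 n)$ in an unweighted graph with expected amortized update time $n^{o(1)}$ against an oblivious adversary. The stretch bound holds with certainty. Forster and Goranci [STOC 2019] obtained stretch $n^{o(1)}$ with update time $n^{1/2+o(1)}$. Later work made the update time subpolynomial, but the stretch remained $n^{o(1)}$. More generally, we achieve stretch $L^{O(L)}\log^7 n$ with update time $n^{O(1/L)}$.

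Earlier algorithms lose at least a logarithmic factor on each level of a hierarchy, and these losses multiply. We avoid this with two components. The first is a dynamic low-diameter decomposition that chooses its scale at random and loses a factor independent of $n$. The second maintains a shallow low-stretch tree inside each cluster. It is a shortest path tree for randomly perturbed edge lengths that only grow over time, and a potential argument shows that it rarely has to be recomputed.
\end{abstract}

\section{Introduction}

A spanning tree is the sparsest subgraph that keeps a graph connected. How much of the metric can it keep as well? The \emph{stretch} of an edge is the distance between its endpoints in the tree. A cycle shows that some edge may need stretch $n-1$, so Alon, Karp, Peleg, and West~\cite{AKPW95} asked for a small \emph{average} stretch. Every graph has a spanning tree of average stretch $O(\log n)$, which is optimal~\cite{Haj26,AKPW95}. Such trees are used in solvers for Laplacian systems~\cite{ST14} and in algorithms for minimum-cost flow~\cite{CKL22,BCK23}, where the graph changes as the algorithm runs.

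Forster and Goranci~\cite{FG19} were the first to maintain a low-stretch tree under edge insertions and deletions. For unweighted graphs and an oblivious adversary, they achieved expected average stretch $n^{o(1)}$ with expected amortized update time $n^{1/2+o(1)}$. The update time has since been reduced to $n^{o(1)}$~\cite{CZ20,BCK23}. The stretch of these algorithms, however, is much larger than the polylogarithmic bounds known in the static setting.

In this paper, we show that polylogarithmic stretch is possible with subpolynomial update time.

\paragraph*{Related Work.}
The static construction of~\cite{AKPW95} has stretch $2^{O(\sqrt{\log n\log\log n})}$. Elkin et al.~\cite{EEST08} gave the first polylogarithmic bound. Abraham and Neiman~\cite{AN19} achieved $O(\log n\log\log n)$ in nearly linear time, and Hajiaghayi~\cite{Haj26} recently achieved $O(\log n)$ in polynomial time. Dorkofikis et al.~\cite{DHP26} showed that a shortest path tree has expected stretch $O(\log^5 n)$ once the edges cut by a hierarchy of low-diameter decompositions are lengthened by random amounts. Our trees inside clusters are based on their idea.

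In the dynamic setting, Chechik and Zhang~\cite{CZ20} obtained stretch $n^{o(1)}$ and amortized update time $n^{o(1)}$ in the model of~\cite{FG19}. Van den Brand et al.~\cite{BCK23} obtained subpolynomial stretch and update time deterministically, also for weighted graphs. Forster, Goranci, and Henzinger~\cite{FGH21} maintain trees that need not be subgraphs, with a stretch guarantee for every pair of nodes. For polynomial weights and constant $i\ge2$, they get stretch $O(\log^{3i-2}n)$ with update time $m^{1/i+o(1)}$. In all of these algorithms, subpolynomial update time requires an unbounded number of levels, and each level multiplies the stretch bound by at least $\log n$.

Our decomposition starts from the random-shift clustering of Miller, Peng, and Xu~\cite{MPX13}. Haeupler and Wajc~\cite{HW16} and Czumaj and Davies~\cite{CD17} discovered, in work on radio networks, that a random scale brings nodes closer to their cluster centers. Kyng, Probst Gutenberg, and Rieder~\cite{KPR25} analyze this clustering across scales to obtain static tree embeddings. Carving balls around nodes that have drifted away from a random center is a technique of~\cite{CZ20}. Its combination with the random radii of Bartal~\cite{Bar96} appears in~\cite{FGH21}.

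\paragraph*{Our Results.}
Our main result is the following.

\begin{theorem}\label{thm:main}
A spanning forest of average stretch $O(\log^8 n)$ can be maintained in an unweighted, undirected graph under edge insertions and deletions with expected amortized update time $n^{O(\log\log\log n/\log\log n)}=n^{o(1)}$. The stretch bound always holds, and the time bound holds against an oblivious adversary.
\end{theorem}

To our knowledge, no earlier algorithm with subpolynomial update time has polylogarithmic stretch. The theorem is one point on a trade-off.

\begin{theorem}\label{thm:tradeoff}
In the same setting, for every integer $2\le L\le\sqrt{\log n/\log\log n}$, a spanning forest of average stretch $L^{O(L)}\log^7 n$ can be maintained with expected amortized update time $n^{O(1/L)}$.
\end{theorem}

For every constant $\epsilon>0$ this gives stretch $O(\log^7 n)$ with update time $O(n^\epsilon)$, where the exponent $7$ does not depend on $\epsilon$. Letting $L$ grow slowly gives stretch $\log^{7+o(1)}n$ with update time $n^{o(1)}$.

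The main building block is a dynamic \emph{$r$-reduction} (Definition~\ref{def:reduction}). It consists of a forest $F$ of clusters and a smaller unweighted graph $G'$. Each \emph{outer} edge, in particular each edge between clusters, is represented in $G'$ by a path. One step in $G'$ corresponds to $O(r)$ steps in the input graph.

\begin{theorem}\label{thm:reduction}
Let $N$ and $k\ge8$ be powers of two, let $1\le b\le\log N$ be an integer, and suppose that $K=2^bk\le N^2$. There is a number $\lambda=O(1+\log N/b)$ with the following property. For a fully dynamic multigraph $G=(V,E)$ that never has more than $M\le N/2$ edges, one can maintain a number $r\ge k$ and an $r$-reduction such that after every update
\begin{enumerate}
\item $G'$ has at most $2\lambda|E|/r$ edges, and
\item the edges that are not outer have total stretch $O(\lambda\log^7N)\cdot|E|$ in $F$.
\end{enumerate}
Against an oblivious adversary, the expected amortized update time is $(K\log N)^{O(1)}$, and the expected amortized number of edge updates to $G'$ is $2^b\log^{O(1)}N$. Even between these edge updates, $G'$ has at most $\lambda M/k$ edges.
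\end{theorem}

The strongest statement one could hope for is stretch $O(\log n)$ with polylogarithmic update time. We do not prove it. Each of our levels still loses at least a constant factor, so polylogarithmic stretch \emph{and} polylogarithmic update time remains open. Unlike~\cite{BCK23}, our algorithm is randomized and does not handle edge weights.

\paragraph*{Structure of this Paper.}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} explains the main ideas. Section~\ref{sec:forest} derives Theorems~\ref{thm:main} and~\ref{thm:tradeoff} from Theorem~\ref{thm:reduction}. Section~\ref{sec:ldd} proves Theorem~\ref{thm:reduction}, using a data structure for a single cluster that we construct in Section~\ref{sec:tree}.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Graphs.}
Graphs are undirected and have no loops. The graphs we construct may have parallel edges. We write $\dist_H$ for the unweighted distance in $H$, and $\dist_w$ for the distance under edge lengths $w$. The \emph{total stretch} of a spanning forest $T$ of $G=(V,E)$ is
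\[
\str_T(G)=\sum_{(u,v)\in E}\dist_T(u,v),
\]
and its average stretch is $\str_T(G)/|E|$. We write $\log$ for the binary logarithm and assume that $n$ and $N$ are sufficiently large.

\begin{definition}\label{def:reduction}
An \emph{$r$-reduction} of $G$ consists of the following.
\begin{enumerate}
\item A partition of $V$ into clusters, each with a spanning tree rooted at a center. The union of these trees is $F$, and $\depth(v)$ is the distance in $F$ from $v$ to its center.
\item A set of \emph{outer} edges, which is disjoint from $F$ and includes every edge between different clusters.
\item For each outer edge $e=(u,v)$, an integer $\ell(e)\ge2$ with $\depth(u)+\depth(v)\le2r\ell(e)$.
\end{enumerate}
The \emph{reduced graph} $G'$ has one node per cluster. For each outer edge $e=(u,v)$ it has a path $\pi(e)$ with $\ell(e)$ edges and new interior nodes between the clusters of $u$ and $v$. If these clusters coincide, $\pi(e)$ is a cycle.
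\end{definition}

\paragraph*{Exponential Distribution.}
We assume that exponential random variables can be sampled, added, and compared in constant time. Memorylessness is used in the following form.

\begin{observation}\label{obs:exp}
If $X$ is exponential with mean $\mu$, then for every $t\in[-\infty,\infty)$ and $x\ge0$,
\[
\Pr[t<X\le t+x]\le(x/\mu)\Pr[X>t].
\]
\end{observation}

\paragraph*{Dynamic Algorithms.}
A fully dynamic graph starts with no edges, and isolated nodes need no processing. An oblivious adversary fixes the updates in advance. Expected amortized update time $t$ means that any $q$ updates take expected total time at most $qt$. All changes to the maintained forest are reported explicitly.

We use the \emph{ES-tree} of Even and Shiloach~\cite{ES81}, as extended to positive integer lengths by King~\cite{Kin99}. Given a connected graph with $m$ edges, a source, and a bound $D$, it maintains under edge deletions all distances from the source that are at most $D$, together with a shortest path tree on the corresponding nodes. Its total time is $\tilde O(mD)$.

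\section{Technical Overview}\label{sec:overview}

This section is informal, and the proofs do not rely on it.

\paragraph*{Low-Stretch Forest.}
The hierarchy of~\cite{AKPW95,FG19} repeatedly contracts clusters of radius about $r$. It loses in two ways. An edge inside a cluster is charged the full diameter, which forces $r$ to be small and the levels to be many. In addition, a fraction of about $(\log n)/r$ of the edges survives each level while paths become $r$ times longer, so each level multiplies the stretch by $\log n$.

We use only $L$ levels, with $r$ about $n^{\Theta(1/L)}$. Inside each cluster we keep a tree of small depth and polylogarithmic average stretch. This polylogarithmic factor is paid once, on the level where an edge disappears. The only factor that multiplies across levels is $r|E(G')|/|E|$, and we make it $O(L^2)$.

\paragraph*{Low-Diameter Decomposition.}
In random-shift clustering at scale $r$, an edge is cut with probability $O(1/r)$. The logarithm enters through the distance from a node to its center. In expectation, this distance is at most $r$ times the increase of a certain potential between the scales $r$ and $2r$. The potential has range $O(\log n)$, so a scale drawn from $b$ consecutive powers of two loses only $O(1+\log n/b)$.

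The same potential decreases under deletions. While it has dropped only slightly, almost all nodes keep a short path to their center inside their own cluster. We remove the other nodes by ball carving. This loses logarithmic factors, but only on a tiny part of the graph. We resample when the accumulated cost becomes too large, which happens only polylogarithmically often. Insertions are handled lazily, as in~\cite{FG19}.

\paragraph*{Trees Inside Clusters.}
A cluster may be huge, but its depth $D$ is small, so we can afford to recompute its tree $D^{O(1)}$ times. This alone is not enough, since a few deletions near the root can disconnect most of a fixed tree.

Following~\cite{DHP26}, we take a shortest path tree after lengthening the edges cut by partitions at all scales and adding noise. We only ever refine the partitions, so the expected noisy distances from the root can only grow. Because of the noise, a shortest path usually beats every other path by a noticeable margin. Hence, if deletions are likely to hit many tree paths, the expected distances must grow noticeably. The same holds if the partitions are too coarse to guarantee low stretch, because refining them then lengthens many tree paths. Distances never exceed $D$, so either event can occur only $D^{O(1)}$ times.

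\section{Dynamic Low-Stretch Forest}\label{sec:forest}

\subsection{Lifting a Forest through a Reduction}

\begin{lemma}\label{lem:lift}
Consider an $r$-reduction of $G$ and a spanning forest $T'$ of $G'$. Let $T$ consist of $F$ and the outer edges $e$ with $\pi(e)\subseteq T'$. Then $T$ is a spanning forest of $G$, and the outer edges have total stretch at most $2r|E(G')|+3r\str_{T'}(G')$ in $T$.
\end{lemma}

\begin{proof}
The interior nodes of the paths $\pi(e)$ have degree two. Thus every path in $T'$ between two clusters is a concatenation of whole paths $\pi(f)$. A cycle formed by the chosen outer edges among the clusters would give a cycle in $T'$. It follows that $T$ is a spanning forest.

Let $e=(u,v)$ be an outer edge with endpoints in the clusters $S$ and $S'$. Follow the path from $S$ to $S'$ in $T'$, and cross each cluster through its center. An outer edge $f=(x,y)$ on this route contributes $\depth(x)+1+\depth(y)\le3r\ell(f)$. Therefore
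\[
\dist_T(u,v)\le2r\ell(e)+3r\dist_{T'}(S,S').
\]
By the triangle inequality, $\dist_{T'}(S,S')$ is at most the total stretch of the edges of $\pi(e)$. Now sum over $e$.
\end{proof}

\subsection{The Hierarchy}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Let $N$ be the power of two with $n^2\le N<2n^2$, and set
\[
k=2^{\lceil 2\log N/L\rceil},\qquad b=\lceil\log N/L^2\rceil .
\]
Then $K\le N^2$, $K=N^{O(1/L)}$, and $\lambda=O(L^2)$. Since $\sqrt k\ge N^{1/L}\ge2^{\sqrt{\log N}}$, we also have $\lambda\le\sqrt k$.

Let $G_0$ be the input graph. For $0\le i<L$, run an independent copy of Theorem~\ref{thm:reduction} on $G_i$, and let $G_{i+1}$ be its reduced graph. The graph $G_i$ never has more than $(N/2)k^{-i/2}$ edges, so $G_L$ has none. Let $T_L$ be empty and obtain $T_i$ from $T_{i+1}$ by Lemma~\ref{lem:lift}. We output $T_0$.

Let $\alpha_L=0$. If $\str_{T_{i+1}}(G_{i+1})\le\alpha_{i+1}|E(G_{i+1})|$, then Theorem~\ref{thm:reduction} and Lemma~\ref{lem:lift} give $\str_{T_i}(G_i)\le\alpha_i|E(G_i)|$ for
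\[
\alpha_i=O(\lambda\log^7N)+2\lambda(2+3\alpha_{i+1}).
\]
Hence $\alpha_0\le O(\lambda)^L\log^7N=L^{O(L)}\log^7n$.

The updates to $G_i$ depend only on the input and on the random choices of the levels below $i$. Conditioned on those choices, level $i$ faces an oblivious adversary. By induction, $q$ input updates cause an expected number of at most $q(2^b\log^{O(1)}N)^i$ updates to $G_i$. This is $qN^{O(1/L)}$, because both $bL$ and $L\log\log N$ are $O(\log N/L)$. Each update takes expected amortized time $(K\log N)^{O(1)}=N^{O(1/L)}$.

Finally, we keep a counter of $|\pi(e)\cap T_{i+1}|$ for each outer edge $e$. A change to $T_{i+1}$ or $G_{i+1}$ then takes constant time and causes at most one change to $T_i$. Thus the forests can be maintained within the same time bound.
\end{proof}

Theorem~\ref{thm:main} follows by taking $L=\lfloor\gamma\log\log n/\log\log\log n\rfloor$, where the constant $\gamma>0$ is small enough that $L^{O(L)}\le\log n$.

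\section{Dynamic Low-Diameter Decomposition}\label{sec:ldd}

We prove Theorem~\ref{thm:reduction} in three steps. We first collect properties of the static clustering, then handle deletions, and finally add insertions.

\subsection{Static Clustering at a Random Scale}

Let $H$ be a graph on at most $N$ nodes and let $r\ge1$. Each node $z$ draws an independent exponential shift $\delta_z$ with mean $1$. The \emph{score} of $z$ at $v$ is $\delta_z-\dist_H(v,z)/r$. We use the following notation.
\begin{itemize}
\item $f_H(v)$ is the highest score at $v$, and $\phi_H(v,r)=\E[f_H(v)]$.
\item $c(v)$ is the almost surely unique node with this score, and $a(v)=\dist_H(v,c(v))$.
\item $g(v)$ is the difference between the two highest scores at $v$, possibly $\infty$.
\end{itemize}
The clusters of~\cite{MPX13} are the sets of nodes with a common center $c(v)$. They are found by one run of Dijkstra's algorithm from an additional source.

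\begin{lemma}\label{lem:shift}
For every node $v$ the following hold.
\begin{enumerate}
\item[(a)] $\Pr[g(v)\le x\mid c(v)=z]\le x$ for all $z$ and $x\ge0$. If $v$ has a neighbor in another cluster, then $g(v)\le2/r$.
\item[(b)] $1\le\phi_H(v,r)\le1+\ln N$ and $\E[a(v)]/r\le2\bigl(\phi_H(v,2r)-\phi_H(v,r)\bigr)$.
\item[(c)] Let $H'$ arise from $H$ by deleting edges, and let $\Delta(v)=f_H(v)-f_{H'}(v)\ge0$, using the same shifts. If $\Delta(v)<g(v)$, then $H'$ contains a path from $v$ to $c(v)$ of length $a(v)+r\Delta(v)$ inside the cluster of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix all shifts except $\delta_z$. Then $c(v)=z$ exactly when $\delta_z$ exceeds some threshold, and $g(v)$ is the amount by which it does. Apply Observation~\ref{obs:exp}. For the second claim, note that scores at adjacent nodes differ by at most $1/r$. So for a neighbor $u$, the score of $c(u)$ at $v$ is at least $f_H(u)-1/r\ge f_H(v)-2/r$.

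(b) We have $\delta_v\le f_H(v)\le\max_z\delta_z$, and the maximum has expectation at most $1+\ln N$. At scale $2r$, the score of $c(v)$ at $v$ is $f_H(v)+a(v)/(2r)$. Take expectations.

(c) Let $z$ have the highest score at $v$ in $H'$, and let $P$ be a shortest path from $v$ to $z$ in $H'$. Let $y$ be a node of $P$. In $H$, the score of $c(y)$ at $y$ is at least that of $z$, which is at least $\delta_z-|P[y,z]|/r$. Hence the score of $c(y)$ at $v$ in $H$ is at least
\[
\delta_z-|P|/r=f_{H'}(v)>f_H(v)-g(v).
\]
This forces $c(y)=c(v)$. The same lower bound holds for the score of $z$ at $v$, so $z=c(v)$. Finally, $|P|=r(\delta_z-f_{H'}(v))=a(v)+r\Delta(v)$.
\end{proof}

Taking $H'=H$ in (c) shows that every node $v$ has distance $a(v)$ from its center inside its cluster.

\subsection{Decremental Decomposition}\label{sec:decremental}

Let $H_0\supseteq H_1\supseteq\cdots$ be a finite sequence of graphs, fixed in advance, where $H_t$ is the graph at time $t$. Their common node set consists of the non-isolated nodes of $H_0$. Let $m=|E(H_0)|\ge1$, and let $\vol(S)$ be the sum of the degrees in $H_0$ of the nodes in $S$. Set
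\[
\theta=1/\log^2N,\qquad D=4K\log N\le N^3,
\]
and let $r$ be a power of two with $k\le r<K$.

\paragraph*{Clusters.}
A cluster is created at some time $t$ from a node set $S$, a center $z\in S$, and integer \emph{offsets} $0\le a(v)\le D-r$. We require that $a(z)=0$, that offsets of adjacent nodes of $H_t[S]$ differ by at most one, and that $\dist_{H_t[S]}(v,z)\le a(v)+r$ for all $v\in S$. The \emph{volume} of the cluster is $\vol(S)$.

A cluster can lose nodes but never gains any. Its graph $C$ is the subgraph of the current $H_t$ induced by its remaining nodes. Each cluster has its own integer edge lengths $w\le N^4$, which start at $1$ and only increase. The \emph{excess} of the cluster is the sum of all increases so far. We write $w^*(e)$ for the last length that $e$ has in this cluster.

A node $v$ is \emph{late} if $\dist_w(v,z)>a(v)+r$ in $C$, and the cluster is \emph{settled} if no node is late. Procedure \textsc{Settle} repeats the following as long as there is a late node $v$. It removes from the cluster the ball around $v$ given by the next lemma, and turns this ball into a new cluster. The new cluster has offsets zero, and its center is drawn with probability proportional to volume. This is valid because any two nodes of the ball are within distance $r/4$ inside it. All other choices of \textsc{Settle} follow a fixed deterministic rule.

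\begin{lemma}[Region growing]\label{lem:region}
For every node $v$ of $C$, one can find a ball $B$ around $v$ of radius at most $r/8$ under $w$ that is left by at most $O(\log N/r)\cdot w(E_B)$ edges. Here $E_B$ is the set of edges of $C$ with an endpoint in $B$. The time is $O(\vol(B)\log N+r)$.
\end{lemma}

\begin{proof}
Let $b_i$ edges leave the ball $B_i$ of radius $i$, and let $s_i=b_0+\dots+b_i$. An edge $e$ is counted for at most $w(e)$ radii, so $s_i\le w(E_{B_i})\le N^5$. Let $\beta=40\ln N/r$, and run Dijkstra's algorithm up to the first $i$ with $b_i\le\beta s_i$. Suppose that no $i\le r/8$ qualifies. Then $\beta<1$, $s_0\ge1$, and $s_i>s_{i-1}/(1-\beta)\ge e^\beta s_{i-1}$ for $1\le i\le r/8$. This gives $s_{r/8}>N^5$, a contradiction.
\end{proof}

The edges of $E_B$ leave the cluster together with $B$. Summing over all balls removed from one cluster, the number of edges they cut is therefore at most
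\begin{equation}\label{eq:cuts}
O(\log N/r)\cdot(\text{total volume of these balls}+\text{excess of the cluster}).
\end{equation}

Each cluster runs the following data structure with fresh randomness. We construct it in Section~\ref{sec:tree}.

\begin{lemma}\label{lem:tree}
For a cluster of volume $W$ there is an algorithm that increases lengths from time to time, calls \textsc{Settle} after every deletion and every batch of increases, and maintains a spanning tree of $C$. Conditioned on everything up to the creation of the cluster, it has the following properties.
\begin{enumerate}
\item[(T1)] $\E[w^*(e)]\le1+\theta$ for every edge $e$.
\item[(T2)] After every update, each node $v$ has depth at most $2(a(v)+r)$ in the tree.
\item[(T3)] After every update, the tree has total stretch $O(\log^7N)\cdot(W+\text{excess})$ in $C$.
\item[(T4)] The expected total time is $W(K\log N)^{O(1)}$, not counting the work inside new clusters.
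\end{enumerate}
\end{lemma}

The next two lemmas limit how much \textsc{Settle} removes.

\begin{lemma}\label{lem:protected}
Consider a cluster created from $S$, and a time $t'$ not before its creation. Call $y\in S$ \emph{protected} if $H_{t'}[S]$ contains a path $P$ from $y$ to $z$ with $w^*(P)\le a(y)+r/2$. No protected node is removed up to and including time $t'$. In particular, the center is never removed.
\end{lemma}

\begin{proof}
Every node $y'$ on such a path is protected as well, since
\[
w^*(P[y',z])\le a(y)+r/2-|P[y,y']|\le a(y')+r/2.
\]
Consider the first removed ball that contains a protected node $y$, and let $v$ be the late node around which it was grown. Just before the removal, the whole path of $y$ lies in $C$. Also $a(y)\le a(v)+r/8$. Hence $\dist_w(v,z)\le r/8+a(y)+r/2<a(v)+r$, so $v$ was not late.
\end{proof}

\begin{lemma}\label{lem:halving}
Suppose that \textsc{Settle} creates a cluster from $S$. The expected total volume of this cluster and of all clusters that descend from it is $O(\log N)\vol(S)$.
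\end{lemma}

\begin{proof}
Let $W=\vol(S)$. We show that with probability at least $1/2$, every ball ever removed from this cluster has volume at most $3W/4$.

Let $\tau$ be the last time at which $H_\tau[S]$ contains an unweighted ball $B$ of radius $r/8$ with volume more than $3W/4$. The time of creation has this property. Both $\tau$ and $B$ are determined before the center $z$ is drawn. Balls removed after time $\tau$ have volume at most $3W/4$ by the choice of $\tau$.

With probability at least $3/4$ we have $z\in B$. Fix such a $z$, and for each $v\in B$ fix a path $P_v$ to $z$ in $H_\tau[S]$ with at most $r/4$ edges. By (T1) and Markov's inequality, $w^*(P_v)-|P_v|>r/4$ has probability at most $\theta$. Otherwise $v$ is protected for time $\tau$. So with probability at least $1-4\theta$, the unprotected nodes of $B$ have volume at most $W/4$. In that case the protected nodes have volume more than $W/2$, and by Lemma~\ref{lem:protected} every ball removed up to time $\tau$ has volume less than $W/2$. The claim follows because $\frac34(1-4\theta)\ge\frac12$.

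Now follow one node through the clusters that contain it. Their volumes lie in $[1,N]$ and never increase. Conditioned on the past, with probability at least $1/2$ the current cluster is the last one or the next one is smaller by a factor of at least $4/3$. Thus the node belongs to $O(\log N)$ clusters in expectation.
\end{proof}

\paragraph*{Runs.}
A \emph{run} started at time $t$ draws $r$ uniformly from $R=\{k,2k,\dots,2^{b-1}k\}$ and draws shifts for $H_t$. It is \emph{aborted} if some shift exceeds $3\ln N$, which has probability at most $N^{-2}$. Otherwise $a(v)\le3r\ln N$ for all $v$, because $f_{H_t}(v)\ge0$. The run then creates the random-shift clusters with offsets $a(v)$. We call these clusters \emph{primary}, and those created by \textsc{Settle} \emph{secondary}.

The \emph{label} of a node is $\ell(v)=\lceil a(v)/r\rceil+1\le4\log N$, where $a(v)$ is its current offset. Labels never increase during a run, and they equal $1$ in secondary clusters. An edge $e=(u,v)$ becomes outer as soon as its endpoints are in different clusters. At that moment we fix $\ell(e)=\ell(u)+\ell(v)$. By (T2), this gives an $r$-reduction after every update.

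The \emph{cost} of the run is $r\Lambda+A+Y$, where
\begin{itemize}
\item $\Lambda$ is the sum of $\ell(e)$ over all edges that have become outer, including deleted ones,
\item $A$ is the total volume of all secondary clusters created so far, and
\item $Y$ is the total excess of all clusters.
\end{itemize}
The cost never decreases. If a run is aborted or its cost exceeds $(\lambda-1)m$, we discard it and immediately start an independent run. In the analysis, we imagine that a run which is not aborted continues to the end of the sequence.

\begin{lemma}\label{lem:runs}
For a suitable $\lambda=O(1+\log N/b)$, the expected number of runs is $O(\log^6N)$.
\end{lemma}

\begin{proof}
Define
\[
\Phi(t)=\sum_{r\in R}\sum_v\vol(v)\,\phi_{H_t}(v,r).
\]
Every term is non-increasing in $t$. By Lemma~\ref{lem:shift}(b), $\Phi$ drops by at most $2mb\ln N$ in total. Grouping times by the value of $\lfloor\Phi(t)/(\theta^2m)\rfloor$ thus gives $O(\log^6N)$ intervals, which do not depend on any random choice. It suffices to show that a run started at time $t$ survives through the last time $t'$ of its interval with probability at least $1/2$.

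We bound the expected cost at time $t'$, counting an aborted run as zero. Let $\ell_0(v)$ be the initial label of $v$. Averaging Lemma~\ref{lem:shift}(b) over $r\in R$ gives a telescoping sum, so
\[
\E[\ell_0(v)]\le\lambda_0:=2+2\ln N/b .
\]

\emph{Initial outer edges.} These contribute at most $\sum_v\vol(v)\ell_0(v)\mathbf 1[g(v)\le2/r]$ to $\Lambda$. Given $r$, the label $\ell_0(v)$ is determined by $c(v)$. So by Lemma~\ref{lem:shift}(a), their expected contribution to $r\Lambda$ is at most $4\lambda_0m$.

\emph{Nodes removed from primary clusters.} Let $A_1$ be their volume. Let $\Delta(v)=f_{H_t}(v)-f_{H_{t'}}(v)$. For every $r\in R$ we have $\sum_v\vol(v)\E[\Delta(v)]\le\Phi(t)-\Phi(t')\le\theta^2m$.

Suppose that $\Delta(v)<\theta<g(v)$. Lemma~\ref{lem:shift}(c) gives a path $P$ in $H_{t'}$ from $v$ to its center, inside its primary cluster, with $|P|\le a(v)+r/4\le r\ell_0(v)$. This path is determined by $r$ and the shifts. By (T1), the conditional probability that $w^*(P)-|P|>r/4$ is at most $4\theta\ell_0(v)$. Otherwise $v$ is protected. Lemma~\ref{lem:protected}, Lemma~\ref{lem:shift}(a), and Markov's inequality now give
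\[
\E[A_1]\le\sum_v\vol(v)\Bigl(\theta+\frac{\E[\Delta(v)]}{\theta}+4\theta\,\E[\ell_0(v)]\Bigr)=O(\theta\lambda_0m).
\]

\emph{Volume and excess.} Lemma~\ref{lem:halving} gives $\E[A]=O(\theta\lambda_0m\log N)$. By (T1), a cluster of volume $W$ has expected excess at most $\theta W$. Hence $\E[Y]\le\theta(2m+\E[A])=O(\theta\lambda_0m)$.

\emph{New outer edges.} An edge cut from a primary cluster has $\ell(e)=O(\log N)$. An edge cut from a secondary cluster has $\ell(e)=2$. By~\eqref{eq:cuts}, these edges contribute at most
\[
O(\log^2N)(A_1+Y)+O(\log N)(A+Y)
\]
to $r\Lambda$. Since $\theta=1/\log^2N$, this is $O(\lambda_0m)$ in expectation.

Altogether the expected cost is at most $c\lambda_0m$ for a constant $c$. With $\lambda=1+4c\lambda_0$, the run fails to survive with probability at most $1/4+N^{-2}\le1/2$.
\end{proof}

\subsection{Fully Dynamic Decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
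We work in phases. Suppose that $G$ has $m$ edges when a phase starts. The phase handles the next $u=\lfloor m/(8K\log N)\rfloor$ updates, and the update after those starts a new phase. A phase with $m=0$ is trivial.

We apply Section~\ref{sec:decremental} to the edges that were present at the start of the phase and have not been deleted since. Nodes that were isolated at the start form singleton clusters with label $1$. Every edge $(x,y)$ inserted during the phase is outer. It receives $\ell(x,y)=\ell(x)+\ell(y)$ when it is inserted, and again whenever a run starts.

\emph{Size and stretch.} The inserted edges contribute at most $8u\log N\le m/r$ edges to $G'$. A run that has not been discarded has $r\Lambda\le(\lambda-1)m$. Thus
\[
|E(G')|\le\lambda m/r\le2\lambda|E|/r,
\]
as $|E|\ge m/2$ throughout the phase. By (T3), the other edges have total stretch $O(\log^7N)(2m+A+Y)=O(\lambda\log^7N)|E|$.

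\emph{Updates to $G'$.} When a cluster splits, the side of larger volume keeps the old node of $G'$ and the other side gets a new node. For each outer edge at the latter side, we delete the corresponding end edge of its path and insert it at the new node. An endpoint is moved at most $\log N$ times per run, since each move at least halves the volume of its side.

We pass the changes on only after an update has been fully processed and the run has survived it. When a run is replaced, we delete all edges of $G'$ before inserting the new ones. Hence $G'$ never has more than $\lambda M/k$ edges, and each run causes $O(\lambda m\log N/k)$ updates to $G'$. By Lemma~\ref{lem:runs}, a phase causes $(m/k)\log^{O(1)}N$ such updates in expectation.

\emph{Time.} By Lemma~\ref{lem:halving}, all clusters of a run have expected total volume $O(m\log N)$, even if the run continues to the end of the phase. By (T4), a run takes expected time $m(K\log N)^{O(1)}$, which also covers the bookkeeping above. This bound holds conditioned on all earlier runs. By Lemma~\ref{lem:runs}, a phase therefore takes expected time $m(K\log N)^{O(1)}$.

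A completed phase accounts for $u+1\ge m/(8K\log N)$ updates. Dividing by this number gives both amortized bounds. The last phase is charged to the insertions of the $m$ edges present at its start.
\end{proof}

\section{Decremental Low-Stretch Tree of a Cluster}\label{sec:tree}

It remains to prove Lemma~\ref{lem:tree}. Fix a cluster with volume $W$, center $z$, and current graph $C$. Whenever it is settled, every node satisfies $\dist_w(v,z)\le D$. Set
\[
J=\lceil\log D\rceil=O(\log N),\qquad\kappa=256J\log^2N/\theta=O(\log^5N),\qquad\rho_j=\kappa2^j .
\]
We keep partitions $\mathcal P_0,\dots,\mathcal P_J$ of the nodes of $C$. They need not be nested. The partition $\mathcal P_0$ consists of singletons, and each of the others starts with a single part. Let $Q_j$ be the set of edges between different parts of $\mathcal P_j$. The lengths are
\[
w(e)=\sum_{j:\,e\in Q_j}2^j\le2^{J+1}\le4N^3 .
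\]
A \emph{state} consists of $C$ and the partitions. We write $\sigma\preceq\sigma'$ if $\sigma'$ arises from $\sigma$ by deleting edges, removing nodes, and splitting parts. The state changes only in these ways.

\subsection{Refining the Partitions}

Procedure \textsc{Refine} measures all distances with the lengths at the start of the call. For each $1\le j\le J$ and each part $U\in\mathcal P_j$ it does the following.
\begin{enumerate}
\item Call $y\in U$ \emph{central} if more than $|U|/2$ nodes are within distance $\rho_j/4$ of $y$ in $C[U]$. Test $8\log N$ independent uniform nodes of $U$. If one of them, $y$, is central, mark the nodes at distance more than $\rho_j/2$ from $y$ in $C[U]$. Otherwise mark all of $U$.
\item Set $U'=U$. While $U'$ contains a marked node $v$, draw an exponential variable $\zeta$ with mean $\rho_j/(64\log N)$. Remove the ball of radius $\min\{\zeta,\rho_j/8\}$ around $v$ in $C[U']$ from $U'$, and make it a new part. The nodes that remain in $U'$ form one part.
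\end{enumerate}
A call takes time $W\log^{O(1)}N$. We skip the call if the previous call started in the same state.

\begin{observation}\label{obs:diameter}
Any two nodes that share a part of $\mathcal P_j$ after a call were at distance at most $\rho_j$ in $C$ at the start of the call.
\end{observation}

Indeed, every part lies within distance $\rho_j/2$ of a single node. If the call is skipped, then the previous call left the state unchanged, and the observation carries over from that call.

\begin{lemma}\label{lem:lengths}
For every edge $e$ we have $\E[w^*(e)]\le1+\theta$. This holds even if the times of the calls and the deletions between them depend on earlier random choices.
\end{lemma}

\begin{proof}
Call it a \emph{failure} if some $\zeta$ exceeds $\rho_j/8$, or if Step~1 finds no central node although some ball of radius $\rho_j/8$ in $C[U]$ has more than $|U|/2$ nodes. All nodes of such a ball are central. So each draw and each execution of Step~1 fails with probability at most $N^{-8}$. The state changes $O(NJ)$ times, so only $O(NJ)$ calls are executed. Each involves $O(NJ)$ parts and draws. Hence the probability of any failure is at most $N^{-5}$.

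If Step~1 does not fail, every ball removed from $U$ has at most $|U|/2$ nodes. When a central node $y$ was found, this holds because the ball avoids all nodes within distance $\rho_j/4$ of $y$.

Fix $j\ge1$. Consider a draw of $\zeta$ at scale $j$ such that $e$ is an edge of $C[U']$ and no failure has occurred before. Say that the draw \emph{touches} $e$ if the ball contains an endpoint of $e$. The distances from $v$ to the two endpoints differ by at most $w(e)$. By Observation~\ref{obs:exp}, conditioned on the past,
\[
\Pr[\text{the ball cuts $e$ and }\zeta\le\rho_j/8]\le\frac{64\log N}{\rho_j}\,w(e)\Pr[\text{the draw touches }e].
\]
A touch either puts $e$ into $Q_j$ for good or at least halves the part containing $e$. So at most $\log N$ of these draws touch $e$. Summing over the draws and using $w(e)\le w^*(e)$ gives
\[
\Pr[e\text{ ever enters }Q_j]\le\frac{64\log^2N}{\rho_j}\,\E[w^*(e)]+N^{-5}.
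\]
Multiply by $2^j$ and sum over $j$. By the choice of $\kappa$,
\[
\E[w^*(e)]\le1+\tfrac\theta4\,\E[w^*(e)]+\tfrac\theta4 .
\]
Since $w^*(e)$ is bounded, rearranging proves the lemma.
\end{proof}

\subsection{Sampling a Tree}

Fix a settled state $\sigma$. For every initial edge $e$ of the cluster and every $0\le j\le J$, draw independent exponential \emph{noise} $\xi_{e,j}$ with mean $\mu_j=2^j/(8\log N)$. Define
\[
\tilde w(e)=\sum_{j:\,e\in Q_j}(2^j-\xi_{e,j}).
\]
Let $\mathcal G$ be the event that $\xi_{e,j}\le2^{j-1}$ for all $e$ and $j$. It does not depend on the state, and a union bound gives $\Pr[\mathcal G]\ge7/8$.

Let $P_v$ be the simple path from $v$ to $z$ of minimum length under $\tilde w$. It is almost surely unique, because $Q_0$ contains every edge. On $\mathcal G$ we have $1/2\le w/2\le\tilde w\le w$. In this case the paths $P_v$ form a shortest path tree $\tilde T$, and any two nodes $x,y$ on $P_v$ satisfy
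\begin{equation}\label{eq:hops}
|P_v[x,y]|\le2\dist_w(x,y).
\end{equation}
In particular, $\tilde T$ has depth at most $2D$.

For an edge $f\in P_v$, let $\gap_v(f)$ be the minimum $\tilde w$-length of a simple path from $v$ to $z$ that avoids $f$, minus $\tilde w(P_v)$. The gap is $\infty$ if there is no such path. The following lemma is a variant of the isolation lemma~\cite{MVV87}.

\begin{lemma}\label{lem:isolation}
Let $f\in Q_j$ and let $\mathcal F$ be a fixed family of paths that contain $f$. For all $x\ge0$,
\[
\Pr[P_v\in\mathcal F\text{ and }\gap_v(f)\le x]\le(x/\mu_j)\Pr[P_v\in\mathcal F].
\]
\end{lemma}

\begin{proof}
Fix all noise except $\xi_{f,j}$. This determines the best path through $f$, since $\xi_{f,j}$ affects all such paths equally. If that path is not in $\mathcal F$, both probabilities are zero. Otherwise $P_v\in\mathcal F$ exactly when $\xi_{f,j}$ exceeds some threshold, and $\gap_v(f)$ is the amount by which it does. Apply Observation~\ref{obs:exp}.
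\end{proof}

For $j\ge1$, let $x_j(u)$ be the last node of the longest prefix of $P_u$ that has no edge of $Q_j$. Call $u$ \emph{bad} if $\dist_w(u,x_j(u))>\rho_j$ for some $j\ge1$. The next lemma adapts the stretch analysis of~\cite{DHP26}. They prove that their parts remain small under the new lengths, whereas we account for bad nodes separately.

\begin{lemma}\label{lem:stretch}
There is $\alpha=O(\log^7N)$ such that
\[
\E[\mathbf 1_{\mathcal G}\str_{\tilde T}(C)]\le\alpha\,w(E(C))+4D\,\E[\mathbf 1_{\mathcal G}\vol(\text{bad nodes})].
\]
\end{lemma}

\begin{proof}
Every edge has stretch at most $4D$, so the second term pays for the edges with a bad endpoint. For an edge $e=(u,v)$ and $j\ge1$, we claim that
\begin{equation}\label{eq:tail}
\Pr[\mathcal G,\ u\text{ is not bad, and }\dist_{\tilde T}(u,v)>6\rho_j]\le2w(e)/\mu_j .
\end{equation}
We may assume that $w(e)<\mu_j$. Then $e\notin Q_j$ and $w(e)\le\rho_j$.

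For $f\in Q_j$, let $\mathcal F_f$ be the family of paths whose first edge in $Q_j$ is $f$. These families are disjoint. By Lemma~\ref{lem:isolation}, the probability that $P_u$ has a first edge $f\in Q_j$ and $\gap_u(f)\le2w(e)$ is at most $2w(e)/\mu_j$. Suppose that this does not happen, that $\mathcal G$ holds, and that $u$ is not bad.

We show that $x=x_j(u)$ lies on $P_v$. If $P_u$ has no edge of $Q_j$, then $x=z$. Otherwise $x$ is an endpoint of $f$. The walk that starts with $e$ and continues along $P_v$ has $\tilde w$-length at most $\tilde w(P_u)+2w(e)$, so it must use $f$. As $f\ne e$, we get $f\in P_v$. Now~\eqref{eq:hops} gives
\[
\dist_{\tilde T}(u,v)\le2\dist_w(u,x)+2\dist_w(v,x)\le4\rho_j+2w(e)\le6\rho_j,
\]
which proves~\eqref{eq:tail}.

Since $6\rho_J\ge4D$, the expected stretch of $e$ on the event that $\mathcal G$ holds and $u$ is not bad is at most
\[
6\rho_1+\sum_{j=1}^{J-1}6\rho_{j+1}\cdot\frac{2w(e)}{\mu_j}=O(J\kappa\log N)\,w(e)=O(\log^7N)\,w(e).\qedhere
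\]
\end{proof}

We now define the potential. For a settled state $\sigma$ and an initial node $v$ of the cluster, let $h_\sigma(v)=\tilde w(P_v)$ if $v$ is still present, and let $h_\sigma(v)=D+1$ otherwise. Set
\[
\Psi(\sigma)=\sum_v\vol(v)\,\E[\mathbf 1_{\mathcal G}h_\sigma(v)]\in[0,(D+1)W].
\]
On $\mathcal G$, every present node has $h_\sigma(v)\le D$, and adding an edge to $Q_j$ with $j\ge1$ increases its $\tilde w$-length by at least $1$. Thus $\sigma\preceq\sigma'$ implies $h_\sigma\le h_{\sigma'}$ on $\mathcal G$, and hence $\Psi(\sigma)\le\Psi(\sigma')$.

A node $v$ of $\sigma$ is \emph{hit by} $\sigma'$ if its path $P_v$ in $\sigma$ has an edge that is absent from $\sigma'$ or longer in $\sigma'$. Let
\[
\eta=\frac{\mu_0}{32D^2},\qquad\Gamma=\frac{\eta W}{16D}.
\]

\begin{lemma}\label{lem:stable}
Let $\sigma\preceq\sigma'$ be settled states that do not depend on the noise. If $\Psi(\sigma')<\Psi(\sigma)+\Gamma$, then
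\[
\E[\mathbf 1_{\mathcal G}\vol(\text{nodes hit by }\sigma')]\le W/(8D).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:isolation} with $j=0$ to each edge $f$ and the family of paths through $f$ that have at most $2D$ edges. Summing over $f$ shows that, with probability at most $2D\eta/\mu_0=1/(16D)$, the event $\mathcal G$ holds and some edge of $P_v$ has gap at most $\eta$.

Suppose instead that $\mathcal G$ holds, all edges of $P_v$ have gap more than $\eta$, and $v$ is hit. Every other simple path from $v$ to $z$ misses an edge of $P_v$, so it is longer than $P_v$ by more than $\eta$ already in $\sigma$. The path $P_v$ itself has disappeared in $\sigma'$ or has grown by at least $1\ge\eta$. Hence $h_{\sigma'}(v)\ge h_\sigma(v)+\eta$, which also holds if $v$ has been removed.

By Markov's inequality, the expectation in the lemma is at most
\[
\frac{W}{16D}+\frac{\Psi(\sigma')-\Psi(\sigma)}{\eta}\le\frac{W}{8D}.\qedhere
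\]
\end{proof}

\subsection{Maintaining the Tree}

\paragraph*{Algorithm.}
We keep an ES-tree of depth $D$ from $z$ under the lengths $w$, and rebuild it after every call of \textsc{Refine}. It reveals the late nodes to \textsc{Settle}. The algorithm works in \emph{rounds}. Each round starts in a settled state, and $w$ does not change until the round ends.
\begin{enumerate}
\item Draw fresh noise. If $\mathcal G$ holds, compute $\tilde T$ and its total stretch. \emph{Reject} the round if $\mathcal G$ fails or if $\str_{\tilde T}(C)>8(\alpha\,w(E(C))+W)$.
\item If the round is not rejected, process deletions, calling \textsc{Settle} after each one. Nodes that have not been hit use their parent in $\tilde T$. Nodes that have been hit use their parent in the ES-tree. The round \emph{expires} once the nodes hit during it, including removed ones, have volume more than $W/D$.
\item When the round is rejected or expires, call \textsc{Refine}, then \textsc{Settle}, and start the next round.
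\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
Property (T1) is Lemma~\ref{lem:lengths}.

\emph{Depth.} Starting from a node $v$, the parent pointers follow a shortest path under $w$ until they reach a node $y$ that has not been hit. From there they follow $P_y$, none of whose nodes has been hit. So the pointers form a spanning tree. Distances do not decrease during a round, so~\eqref{eq:hops} bounds the depth of $v$ by
\[
\dist_w(v,y)+2\dist_w(y,z)\le2\dist_w(v,z)\le2(a(v)+r).
\]
This is (T2).

\emph{Stretch.} An edge with no hit endpoint has the same stretch as in $\tilde T$. At most $W/D$ other edges exist, and each has stretch at most $4D$. Together with the test in Step~1 and the bound $w(E(C))\le W+\text{excess}$, this gives (T3).

\emph{Time.} Whenever an edge of $\tilde T$ disappears, we find the newly hit nodes by traversing the part of its subtree that has not been hit before. The stretch of $\tilde T$ is computed with lowest common ancestor queries. Including the ES-tree, \textsc{Refine}, and \textsc{Settle}, a round takes time $WD\log^{O(1)}N$. It remains to bound the number of rounds.

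Condition on the history up to the start of a round, in state $\sigma$. Call the round \emph{successful} if it lasts to the end of the deletion sequence, or if the next round starts with potential at least $\Psi(\sigma)+\Gamma$. We show that this has probability at least $5/8$.

Consider the settled states $\sigma=\sigma_0\preceq\sigma_1\preceq\cdots$ that the remaining deletions would produce if the round never ended. They do not depend on the noise, because the deletions are fixed in advance and \textsc{Settle} chooses its balls deterministically without looking at the noise. Let $\sigma^*$ be the last of them with $\Psi(\sigma^*)<\Psi(\sigma)+\Gamma$. By Lemma~\ref{lem:stable} and Markov's inequality, the probability that the round is not rejected and expires at or before $\sigma^*$ is at most $1/8$. Every other round that is not rejected is successful.

For rejected rounds, consider the possible states $\sigma'$ obtained by applying \textsc{Refine} and \textsc{Settle} to $\sigma$. If all of them satisfy $\Psi(\sigma')\ge\Psi(\sigma)+\Gamma$, then every rejected round is successful.

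Otherwise, fix one with $\Psi(\sigma')<\Psi(\sigma)+\Gamma$. Every bad node $u$ is hit by $\sigma'$. Indeed, for some $j$ the nodes $u$ and $x_j(u)$ are at distance more than $\rho_j$, so \textsc{Refine} separates them in $\mathcal P_j$ by Observation~\ref{obs:diameter}. The prefix of $P_u$ between them then contains a new edge of $Q_j$. Lemmas~\ref{lem:stretch} and~\ref{lem:stable} therefore give
\[
\E[\mathbf 1_{\mathcal G}\str_{\tilde T}(C)]\le\alpha\,w(E(C))+W/2 .
\]
So the round is rejected with probability at most $\Pr[\neg\mathcal G]+1/8\le1/4$.

In both cases, the round is successful with probability at least $5/8$. The potential never decreases and is at most $(D+1)W$, so there are at most $(D+1)W/\Gamma+1=O(D^4\log N)$ successful rounds. The expected number of rounds is thus $O(D^4\log N)$, which proves (T4).
\end{proof}

\end{document}
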